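\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\II}{I\!I}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Int}{Int}

\title[Isometric immersions of positively curved discs]{Isometric immersions of positively curved discs and the total curvature threshold $2\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a compact disc with a smooth metric of positive Gauss curvature. Unlike a sphere, $D$ need not admit an isometric immersion in $\R^3$. We prove that it admits one, smooth up to the boundary, as soon as its total curvature is at most $2\pi$. The classical existence theorems of Pogorelov, Delano\"e and Hong require the boundary to be convex. The constant is optimal: every number larger than $2\pi$ is the total curvature of a real-analytic, positively curved disc with no $C^2$ isometric immersion.

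The immersions come from an oblique boundary value problem for a Darboux-type equation on a larger disc, whose curvature may change sign. The counterexamples are smoothings of a flat disc with two cone points.
\end{abstract}

\maketitle
\tableofcontents

\section{Main statements}

\subsection{The Weyl problem for discs}

Every smooth metric of positive curvature on the sphere is induced by a smooth embedding in $\R^3$. This is the solution of the Weyl problem by Nirenberg \cite{Nir} and Pogorelov \cite{Pog73}. The same holds for complete metrics of positive curvature on the plane, by work of Olovianishnikov and Pogorelov, see \cite{Pog73}. This paper deals with the corresponding problem for surfaces with boundary.

\begin{definition}[Positive discs]
A \emph{positive disc} is a surface $D$ diffeomorphic to the closed unit disc, with a Riemannian metric $g$ which is smooth up to the boundary and has Gauss curvature $K>0$ on $D$. Its \emph{total curvature} is $\int_DK$.
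\end{definition}

Here the Weyl problem is not always solvable. The survey of Gromov and Rokhlin \cite{GR} contains an analytic positive disc with no $C^2$ isometric immersion in $\R^3$. This is a basic obstacle in the boundary value problems for isometric immersions proposed by Yau \cite{Yau}. For instance, Hong's theorem on prescribed boundary mean curvature has to assume that some isometric immersion exists, see \cite{Hong01} and \cite[Theorem 7]{Hong02}. We refer to \cite{Hong02,HH} for accounts of the subject.

One would therefore like an intrinsic condition that guarantees existence. The obvious invariant is the total curvature, which is less than $4\pi$ for every disc contained in a closed convex surface.

\begin{question}\label{q:main}
For which $\Theta>0$ does every positive disc of total curvature $\Theta$ admit an isometric immersion in $\R^3$? In particular, is $\Theta<4\pi$ sufficient?
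\end{question}

We are not aware of any value of $\Theta$ for which a positive answer was known, nor of an earlier counterexample with $\Theta<4\pi$.

\subsection{Discs with convex boundary}

The closest existence results impose a pointwise condition on the geodesic curvature $k$ of the boundary.

\begin{theorem}[Pogorelov \cite{Pog73}, Hong \cite{Hong99}]\label{tm:convex}
A positive disc with $k\geq0$ has an isometric embedding in $\R^3$ with planar boundary, smooth in the interior and Lipschitz up to the boundary. If $k>0$, there is such an embedding which is smooth up to the boundary.
\end{theorem}

The second assertion was first obtained by Delano\"e \cite{Del88} assuming the existence of a subsolution. By the Gauss--Bonnet formula, all the discs in Theorem \ref{tm:convex} have total curvature at most $2\pi$.

\subsection{Discs with arbitrary boundary}

The next two theorems answer Question \ref{q:main} completely: the answer is positive if and only if $\Theta\leq2\pi$.

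\begin{theorem}\label{tm:exist}
Every positive disc of total curvature at most $2\pi$ admits an isometric immersion in $\R^3$ which is smooth up to the boundary.
\end{theorem}

For the existence of an immersion, the condition $k\geq0$ can thus be replaced by $\int_{\partial D}k\geq0$.

\begin{theorem}\label{tm:nonexist}
For every $\Theta>2\pi$ there is a real-analytic positive disc of total curvature $\Theta$ whose interior admits no $C^2$ isometric immersion in $\R^3$.
\end{theorem}

Theorem \ref{tm:exist} cannot be proved by extending $D$ to a complete surface of positive curvature. Take a flat sector of angle $4\pi$, remove a small neighborhood of its apex, round the corners and curve the metric slightly. The resulting positive disc has arbitrarily small total curvature. It contains a ball of some radius $r$ with area larger than $\pi r^2$, so Bishop's inequality rules out such an extension.

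\subsection{Gauss images and boundary mean curvature}

Below the threshold, the proof also controls the unit normal.

\begin{theorem}\label{tm:gauss}
Let $D$ be a positive disc with $\int_DK<\Theta<2\pi$. Then $D$ has a smooth isometric immersion whose Gauss map takes its values in a spherical cap of area $\Theta$.
\end{theorem}

Hong's theorem mentioned above implies the following. If a positive disc has an isometric immersion with mean curvature $H_0$, then every smooth function $H$ on $\partial D$ with $H/\sqrt K-1>4\max_{\partial D}(H_0/\sqrt K-1)$ is the boundary mean curvature of a smooth isometric immersion. Theorem \ref{tm:exist} supplies the hypothesis.

\begin{corollary}
Let $D$ be a positive disc of total curvature at most $2\pi$. There is a constant $C$ such that every smooth function $H>C$ on $\partial D$ is the boundary mean curvature of a smooth isometric immersion of $D$.
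\end{corollary}

\subsection{Related questions}

The immersions constructed here may have self-intersections. We do not know whether every disc as in Theorem \ref{tm:exist} has an isometric \emph{embedding}. Critical values of the total curvature have also been discussed recently in the physics of growing elastic sheets \cite{ZMS}.

\section{Arguments}

The two main theorems have independent proofs. We begin with the shorter one.

\subsection{Discs with no immersion}

Theorem \ref{tm:nonexist} is proved in Section \ref{sc:counter}, in three steps.
\begin{enumerate}
\item We fold a Euclidean kite and glue its short sides to initial segments of its long sides. This gives a flat disc shaped like an open envelope. It has two cone points, whose curvatures add up to slightly more than $2\pi$. We approximate it by positive discs.
\item If all these discs had isometric immersions, these would subconverge to a $1$-Lipschitz map of the kite. We show that the kite is then covered by convex polygons, with vertices on its boundary, on which the limit map preserves distances. This is a weak form of the ruled structure of flat surfaces \cite{HN}, and the proof is a variant of the touching argument of Tompkins \cite{Tom} and Chern--Kuiper \cite{CK}.
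\item The gluing creates shortcuts, which exclude all such polygons through a suitable point.
\end{enumerate}
Rulings of flat regions were also used, in a different way, in the local counterexamples of finite regularity of Pogorelov \cite{Pog71} and Nadirashvili--Yuan \cite{NY}.

\subsection{Existence of immersions}

Theorems \ref{tm:exist} and \ref{tm:gauss} are proved as follows.
\begin{enumerate}
\item We extend $D$ to a disc $\Omega$ with strictly convex boundary by adding a thin collar, in which the curvature may be very negative. We choose a function $f>0$ with $f\geq K$ on $\Omega$ and $f=K$ on $D$, whose integral is close to $\int_DK$.
\item For a small constant $\kappa\geq0$ we consider the problem
\[
\det(\nabla^2u+\kappa g)=fw,\qquad w=1-|\nabla u|^2-2\kappa u,\qquad w\text{ constant on }\partial\Omega .
\]
On $D$ this is a Darboux equation, and a solution gives an immersion. The boundary value of $w$ is an unknown.
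\item The main point is a positive lower bound on $w$ (Section \ref{sc:slope}). It comes from the Gauss--Bonnet formula on the level curves of $w$, and this is where the total curvature is used. The value $\kappa=0$ suffices when $\int_DK<2\pi$. A positive $\kappa$ produces an additional term with a favorable sign, which covers the case $\int_DK=2\pi$.
\item We bound the second derivatives and prove that the boundary condition is uniformly oblique (Section \ref{sc:second}). The problem is a Riemannian relative of the second boundary value problem for the Monge--Amp\`ere equation, and we follow the general plan of Delano\"e \cite{Del91} and Urbas \cite{Urb}. We use a boundary barrier of the type found in Guan \cite{Guan}, and a test function of Pogorelov type.
\item A degree argument modulo $2$, starting from a Euclidean disc, gives a solution (Section \ref{sc:exist}).
\end{enumerate}

\section{Background material}

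This section fixes the notation and recalls the standard results that we need.

\subsection{Notation}

Surfaces are oriented, and $J$ is the rotation by $\pi/2$. Unless stated otherwise, integrals, traces and determinants refer to the Riemannian metric, and symmetric $2$-tensors are identified with endomorphisms. Indices denote components and covariant derivatives in an orthonormal frame, and repeated indices are summed. Along a boundary, $\nu$ is the outward unit normal and $\tau=J\nu$, so that $\nabla_\tau\nu=k\tau$.

An isometric immersion $X$ with unit normal $N$ satisfies $\nabla^2X=\II\,N$. The Gauss equation $\det\II=K$ remains valid when $X$ is only $C^2$ and the metric is smooth \cite{HW}. Conversely, by Bonnet's theorem, a smooth symmetric $2$-tensor on a disc which satisfies the Gauss and Codazzi equations is the second fundamental form of a smooth isometric immersion.

\subsection{The Darboux equations}

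Given a constant $\kappa\geq0$ and a function $u$ on a surface, we write
\begin{equation}\label{eq:notation}
A=\nabla^2u+\kappa g,\qquad h=\tfrac12|\nabla u|^2+\kappa u,\qquad w=1-2h,
\end{equation}
and $n=\sqrt w$ when $w>0$. Then
\begin{equation}\label{eq:dh}
\nabla h=A\nabla u,\qquad h_{ij}=A_{il,j}u_l+A_{il}(A_{lj}-\kappa\delta_{lj}),
\end{equation}
and the Ricci identity reads
\begin{equation}\label{eq:ricci}
A_{il,j}-A_{ij,l}=K(\delta_{ij}u_l-\delta_{il}u_j).
\end{equation}
The next lemma is classical. The case $\kappa=0$ corresponds to a height function, and the case $\kappa>0$ to the squared distance from a point, up to an affine change of unknown.

\begin{lemma}\label{lm:darboux}
Let $u$ be a smooth function on a Riemannian disc, with $w>0$ and $\det A=Kw$. Then the disc has a smooth isometric immersion with $\II=A/n$. If $\kappa=0$, there is a constant unit vector $\mathbf e$ such that $\langle N,\mathbf e\rangle=n$.
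\end{lemma}

\begin{proof}
The Gauss equation is immediate. In a frame which diagonalizes $A$ at a given point, \eqref{eq:dh} and \eqref{eq:ricci} give
\[
n\big((A/n)_{12,1}-(A/n)_{11,2}\big)=Ku_2-\frac{A_{11}h_2}{w}=\Big(K-\frac{\det A}{w}\Big)u_2=0 .
\]
The same holds with the indices exchanged, so the Codazzi equations are satisfied and Bonnet's theorem gives $X$. If $\kappa=0$, then $\mathbf e=dX(\nabla u)+nN$ has norm $1$. Its derivative vanishes, because $dN=-dX\circ A/n$ and $dn=-A(\nabla u,\cdot)/n$.
\end{proof}

\subsection{Oblique boundary value problems and Fredholm maps}\label{ssc:analysis}

In the first two statements below, the domain is a smooth compact planar disc.
\begin{enumerate}
\item[(F1)] Consider a linear elliptic operator of second order with $C^{0,1/2}$ coefficients, and a strictly oblique boundary operator of first order with $C^{1,1/2}$ coefficients. Together they define a Fredholm operator of index $0$ from $C^{2,1/2}$ to $C^{0,1/2}\times C^{1,1/2}$, and the Schauder estimates hold \cite[Section 6.7]{GT}. Consequently, $C^{2,1/2}$ solutions of nonlinear elliptic oblique problems with smooth data are smooth up to the boundary.
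\item[(F2)] Consider an equation $F(x,u,Du,D^2u)=0$ with boundary condition $G(x,u,Du)=0$, where $F$ and $G$ are smooth and $F$ is concave in $D^2u$. Smooth solutions whose $2$-jets stay in a compact set, on which $F$ is elliptic and $G$ is strictly oblique, are bounded in $C^{2,\alpha}$ for some $\alpha>0$ \cite{LT}. By the Schauder estimates they are bounded in $C^3$. The bounds are uniform when $F$ and $G$ vary in a compact smooth family.
\item[(F3)] A smooth Fredholm map between Banach spaces is locally proper. If it is proper on a closed set, the values which are regular for its restriction to that set are dense \cite{Sma}.
\end{enumerate}

\section{Discs with no isometric immersion}\label{sc:counter}

This section contains the proof of Theorem \ref{tm:nonexist}. Convex polygons are allowed to degenerate to segments.

\subsection{Limits of almost flat surfaces}

\begin{lemma}\label{lm:ruled}
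Let $Q\subset\R^2$ be a compact convex polygon with non-empty interior, and let $(U_m)$ be an increasing sequence of open sets with union $\Int Q$. Let $g_m$ be smooth metrics on $U_m$ which converge to the Euclidean metric in $C^2_{\rm loc}$. Let $X_m:(U_m,g_m)\to\R^3$ be $C^2$ isometric immersions which converge locally uniformly to a map $X$.

Then $X$ extends to a $1$-Lipschitz map on $Q$. Moreover, every $p\in\Int Q$ lies in a convex polygon with vertices on $\partial Q$ on which $X$ preserves distances.
\end{lemma}

\begin{proof}
The first assertion follows from the convexity of $Q$. Define $Y:Q\to\R^6$ by
\[
Y(x)=\big(x,\ X(x),\ |x|^2-|X(x)|^2\big).
\]
We claim that $Y(p)$ lies in the convex hull of $Y(\partial Q)$. Otherwise there are $\xi\in\R^2$, $\zeta\in\R^3$ and $\lambda\in\R$ such that
\[
W(x)=\langle\xi,x\rangle+\langle\zeta,X(x)\rangle+\lambda\big(|x|^2-|X(x)|^2\big)
\]
is strictly larger at $p$ than on $\partial Q$. Choose $\varepsilon>0$ and a compact convex neighborhood $Q'\subset\Int Q$ of $p$ such that $W+\varepsilon|x|^2$ is strictly larger at $p$ than on $\partial Q'$. Define $W_m$ like $W$, with $X_m$ in place of $X$. For large $m$, the function $W_m+\varepsilon|x|^2$ attains its maximum over $Q'$ at an interior point $x_m$.

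We take Hessians with respect to $g_m$. Uniformly on $Q'$, we have $\nabla^2\langle\xi,x\rangle=o(1)$ and $\nabla^2|x|^2=2g_m+o(1)$. Also $\nabla^2|X_m|^2=2g_m+2\langle X_m,N_m\rangle\II_m$. So at $x_m$,
\[
0\geq b_m\II_m+2\varepsilon g_m+o(1),\qquad b_m=\langle\zeta-2\lambda X_m,N_m\rangle .
\]
For large $m$ this gives $b_m\II_m\leq-\varepsilon g_m$, and the Gauss equation yields $b_m^2K_{g_m}(x_m)\geq\varepsilon^2$. This is impossible, since $b_m$ is bounded and $K_{g_m}\to0$ uniformly on $Q'$. The claim follows.

Write $Y(p)=\sum t_iY(y_i)$, with finitely many $y_i\in\partial Q$, $t_i>0$ and $\sum t_i=1$. The three components of this identity give
\[
\sum_{i,j}t_it_j\big(|y_i-y_j|^2-|X(y_i)-X(y_j)|^2\big)=0 .
\]
Each term is non-negative, so $X$ preserves the distances between the $y_i$. After composing with an isometry of $\R^3$, we may assume that $X(y_i)=y_i\in\R^2\subset\R^3$. For any convex combination $y=\sum s_iy_i$,
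\[
|X(y)-y|^2+\sum s_i|y-y_i|^2=\sum s_i|X(y)-X(y_i)|^2\leq\sum s_i|y-y_i|^2 .
\]
Hence $X$ is the identity on the convex hull of the $y_i$, which contains $p$.
\end{proof}

\subsection{The envelope}

Fix angles $\pi/3\leq\beta<\alpha<\pi/2$. Let $Q$ be the convex kite with vertices
\[
a=(-1,0),\qquad b=(1,0),\qquad c=(0,\tan\alpha),\qquad d=(0,-\tan\beta).
\]
Its short sides have length $\ell=1/\cos\beta\geq2$. We glue each point of $[a,d]$ to the point of $[a,c]$ at the same distance from $a$. Likewise, we glue each point of $[b,d]$ to the point of $[b,c]$ at the same distance from $b$. Let $P$ be the quotient.

Each of the two gluings closes up a corner of a disc, so $P$ is a closed disc. Its boundary consists of the two segments of the long sides which are left free. Its interior is flat, except for cone points of angle $\alpha+\beta$ at $a$ and $b$.

\begin{lemma}\label{lm:kite}
Let $X:Q\to\R^3$ be a $1$-Lipschitz map which takes equal values at points that are glued together. Then $p=(0,1/2)$ lies in no convex polygon with vertices on $\partial Q$ on which $X$ preserves distances.
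\end{lemma}

\begin{proof}
Call a pair $x,y\in\partial Q$ \emph{taut} if $|X(x)-X(y)|=|x-y|$. A pair is not taut if its distance can be decreased by replacing one or both points by points glued to them. Put $\partial^-=(a,d]\cup(b,d]$ and $\partial^+=(a,c]\cup(b,c]$.

\smallskip
(i) \emph{No pair $x\in\partial^-$, $y\in\partial^+$ is taut.}

Suppose first that $y$ is glued to a point $y'$ of a short side. By symmetry we may assume that $y\in(a,c]$ and $y'\in(a,d]$. Then $|y-a|=|y'-a|$ and $\angle xay'\leq\beta<\alpha\leq\angle xay$. So $|x-y'|<|x-y|$.

Suppose now that $y$ is not glued. By symmetry we may assume that $x\in(a,d]$, so that $x$ is glued to a point $x'\in(a,c]$. Let $\theta=\angle bay$. If $y\in(a,c]$, then $\theta=\alpha$. If $y\in(b,c]$, then $|y-b|>\ell\geq|a-b|$, and the triangle $aby$ shows that $\theta>(\pi-\alpha)/2$. In both cases $\theta>\pi/4$. Hence $\angle x'ay=\alpha-\theta<\beta+\theta=\angle xay$, and $|x'-y|<|x-y|$.

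\smallskip
(ii) \emph{Let $x\in[a,c]$ and $y\in[b,c]$, with $s=|x-a|\leq\ell$ and $t=|y-b|\leq\ell$. If the pair is taut, then $s=t=0$.}

Indeed,
\[
|x-y|^2=\big(2-(s+t)\cos\alpha\big)^2+(s-t)^2\sin^2\alpha .
\]
The squared distance between the corresponding points of $[a,d]$ and $[b,d]$ is given by the same formula with $\beta$ in place of $\alpha$. If $s+t>0$ it is strictly smaller, because $0\leq2-(s+t)\cos\beta<2-(s+t)\cos\alpha$.

\smallskip
Now suppose that a polygon $F$ as in the statement contains $p$. All pairs of points of $F\cap\partial Q$ are taut. The polygon has a vertex in $\partial^+$, so by (i) all its vertices lie on $[a,c]\cup[b,c]$. They do not all lie on one of these sides, since $p$ is interior to the triangle $abc$.

Let $x$ and $y$ be the lowest points of $F\cap[a,c]$ and $F\cap[b,c]$. Both are distinct from $c$, and $F$ is contained in the triangle $xyc$. So $[x,y]$ crosses the vertical axis at height at most $1/2$. The higher of the points $x,y$ is the closer to that axis, so the crossing height is at least half of its height. Thus $x$ and $y$ have height at most $1$, and $|x-a|,|y-b|\leq1/\sin\alpha<\ell$. By (ii), $x=a$ and $y=b$.

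Since $p\notin[a,b]$, the polygon has a further vertex, say on $(b,c]$. It then contains points of $(b,c]$ arbitrarily close to $b$. Each of them forms a taut pair with $a$, which contradicts (ii).
\end{proof}

\subsection{Smoothing the envelope}

\begin{proof}[Proof of Theorem \ref{tm:nonexist}]
Define $\gamma\in(0,1)$ by $2\pi(1-\gamma)=\alpha+\beta$. Since $\Theta>2\pi$, we can choose $\alpha$ and $\beta$ so close to $\pi/2$ that $4\pi\gamma<\Theta$.

The cone metric $g_P$ makes $\Int P$ a simply connected, non-compact Riemann surface. Identify it with $\{|z|<R\}$, where $R\in\{1,\infty\}$. If $z_1,z_2$ are the cone points, then
\[
g_P=|z-z_1|^{-2\gamma}|z-z_2|^{-2\gamma}e^{2\varphi}|dz|^2
\]
for a function $\varphi$ which is harmonic on $\{|z|<R\}$. Take radii $r_m$ increasing strictly to $R$. On $D_m=\{|z|\leq r_m\}$ define $g_m=e^{2\varphi_m}|dz|^2$ by
\[
\varphi_m=\varphi-\frac\gamma2\sum_{j=1}^2\log\Big(|z-z_j|^2+\frac1m\Big)-\frac{\lambda_m}{2m}\Big(\frac{|z|}{r_m}\Big)^{2m},
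\]
where $\lambda_m>0$ is to be chosen. This metric is real-analytic. Its curvature measure has Euclidean density
\[
-\Delta\varphi_m=\sum_{j=1}^2\frac{2\gamma/m}{(|z-z_j|^2+1/m)^2}+\frac{2m\lambda_m|z|^{2m-2}}{r_m^{2m}}>0 .
\]
The sum over $j$ has integral less than $4\pi\gamma$ on $D_m$, and the last term has integral $2\pi\lambda_m$. We can therefore choose $\lambda_m\in(0,\Theta/2\pi)$ so that $(D_m,g_m)$ is a positive disc of total curvature exactly $\Theta$. Note that $g_m\leq g_P$, and that $g_m\to g_P$ smoothly on compact subsets of $\Int P\setminus\{z_1,z_2\}$.

Suppose that the interior of every $(D_m,g_m)$ has a $C^2$ isometric immersion $X_m$, normalized by $X_m(0)=0$. These maps do not increase $g_P$-lengths. So a subsequence converges locally uniformly to a continuous map on $\Int P$.

Pull the metrics and maps back to $\Int Q$, where Lemma \ref{lm:ruled} applies. The $1$-Lipschitz extension of the limit to $Q$ respects the gluing. For the points of $[a,d)\cup[b,d)$ this holds because they project to $\Int P$, and for $d$ it follows by continuity. The conclusion of Lemma \ref{lm:ruled} now contradicts Lemma \ref{lm:kite}. So one of the discs $(D_m,g_m)$ has the required property.
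\end{proof}

\section{A lower bound from the total curvature}\label{sc:slope}

We now turn to existence. In this section we set up the boundary value problem, and show that its right-hand side stays away from zero.

\subsection{The boundary value problem}

Let $\Omega$ be a smooth compact disc with a base point $o$.

\begin{definition}[Admissible data]\label{df:data}
\emph{Admissible data} on $\Omega$ consist of a smooth metric $g$, a smooth function $f$ and a constant $\kappa\geq0$ such that:
\begin{enumerate}
\item[(a)] $k>0$ on $\partial\Omega$, while $f>0$ and $f\geq K$ on $\Omega$;
\item[(b)] $8\kappa\diam\Omega\leq1$ and $64\kappa^2\leq\min f$;
\item[(c)] the following number is positive:
\[
\eta=2\pi+\kappa\Big(\frac{\pi}{4\sqrt{\max f}}-\kappa\Area\Omega\Big)-\int_\Omega f .
\]
\end{enumerate}
\end{definition}

No sign is imposed on $K$. We keep the notation \eqref{eq:notation}.

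\begin{definition}[Solutions]\label{df:solution}
A \emph{solution} is a function $u\in C^\infty(\Omega)$ with $u(o)=0$ such that
\begin{equation}\label{eq:open}
A>0\ \text{ and }\ w>0\ \text{ on }\Omega,\qquad u_\nu>0\ \text{ on }\partial\Omega,
\end{equation}
and such that, for some constant $\sigma$,
\begin{equation}\label{eq:bvp}
\det A=fw\ \text{ on }\Omega,\qquad h=\sigma\ \text{ on }\partial\Omega .
\end{equation}
We denote by $n_0=\sqrt{1-2\sigma}$ the boundary value of $n$.
\end{definition}

Until the end of Section \ref{sc:second}, $u$ is a solution for admissible data.

\begin{lemma}\label{lm:first}
\begin{enumerate}
\item $|\nabla u|^2\leq2$ and $2\kappa|u|\leq1/2$ on $\Omega$.
\item $\tr A\geq8\kappa$ at every point where $|\nabla u|\leq1/2$.
\item The function $h$ has no interior local maximum. In particular, $h<\sigma$ in $\Int\Omega$.
\item $\min h\leq0$.
\end{enumerate}
\end{lemma}

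\begin{proof}
Let $M=\max|\nabla u|$. Then $2\kappa|u|\leq2\kappa M\diam\Omega\leq M/4$. Since $w>0$, we get $M^2\leq1+M/4$, and (1) follows.

Where $|\nabla u|\leq1/2$ we then have $w\geq1/4$. So $\tr A\geq2\sqrt{fw}\geq\sqrt f\geq8\kappa$, which is (2).

At a critical point of $h$, \eqref{eq:dh} gives $\nabla u=0$ and $\nabla^2h=A(A-\kappa)$. By (2), the largest eigenvalue of $A$ is greater than $\kappa$. So $\nabla^2h$ has a positive eigenvalue, which proves (3).

Finally, $u_\nu>0$ on the boundary, so $u$ attains its minimum at an interior point. There $h=\kappa\min u\leq0$.
\end{proof}

\subsection{The Gauss--Bonnet formula on level curves}

Where $\nabla u\neq0$, put $e_1=\nabla u/|\nabla u|$, $e_2=Je_1$ and $q=A(e_1,e_1)$. Put $q=0$ elsewhere.

\begin{lemma}\label{lm:levels}
If $n_0\leq t\leq1$, then
\begin{equation}\label{eq:levels}
\int_{\{n>t\}}f\ \geq\ 2\pi(1-t)+\kappa t\int_{\{n>t\}}\frac{q}{n^3}.
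\end{equation}
\end{lemma}

\begin{proof}
On the open set $\{\nabla u\neq0\}=\{\nabla h\neq0\}$, consider the connection form
\[
\omega(V)=\langle\nabla_Ve_1,e_2\rangle=\frac{\nabla^2u(V,e_2)}{|\nabla u|}.
\]
By \eqref{eq:dh},
\begin{equation}\label{eq:wedge}
(dh\wedge\omega)(e_1,e_2)=A_{11}(A_{22}-\kappa)-A_{12}^2=fn^2-\kappa q .
\end{equation}

Let $s\in(\min h,\sigma)$ be a regular value of $h$. Then $\{h\leq s\}$ is a non-empty compact subsurface of $\Int\Omega$. Its components are discs, since a hole would contain a local maximum of $h$. The field $e_1$ points strictly outward along their boundaries, because $\langle\nabla u,\nabla h\rangle=A(\nabla u,\nabla u)>0$. So the angle between $e_1$ and the outward normal has winding number zero, and the integral of $\omega$ over each boundary circle equals that of the geodesic curvature. By the Gauss--Bonnet formula,
\begin{equation}\label{eq:gb}
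\int_{\partial\{h\leq s\}}\omega\ \geq\ 2\pi-\int_{\{h\leq s\}}K .
\end{equation}

Let $s_t=(1-t^2)/2\in[0,\sigma]$, so that $\{h<s_t\}=\{n>t\}$. Let $G(s)=t(1-2s)^{-3/2}$. Then $G(h)=t/n^3$, and
\[
\int_{h(x)}^{s_t}G(s)\,ds=1-\frac{t}{n(x)},\qquad\int_{\min h}^{s_t}G(s)\,ds\geq1-t,
\]
the second relation because $\min h\leq0$. Multiply \eqref{eq:gb} by $G(s)$ and integrate over $s\in(\min h,s_t)$. Sard's theorem, the coarea formula and \eqref{eq:wedge} give
\[
\int_{\{n>t,\ \nabla u\neq0\}}\frac{t}{n^3}\,(fn^2-\kappa q)\ \geq\ 2\pi(1-t)-\int_{\{n>t\}}\Big(1-\frac tn\Big)K .
\]
The integrand on the left is positive where $\nabla u=0$, so we may extend that integral to all of $\{n>t\}$. On this set $\frac tnf+(1-\frac tn)K\leq f$, and \eqref{eq:levels} follows.
\end{proof}

\begin{proposition}\label{pr:slope}
We have $n\geq n_0\geq\min(1/4,\eta/2\pi)$ on $\Omega$. If $\kappa=0$, then $n_0\geq1-\frac1{2\pi}\int_\Omega f$.
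\end{proposition}

\begin{proof}
By Lemma \ref{lm:first}(3), $n>n_0$ in $\Int\Omega$. If $\kappa=0$, then $n_0\leq1$, and the last assertion is \eqref{eq:levels} with $t=n_0$.

In general we may assume that $n_0\leq1/4$. Taking $t=1/2$ in \eqref{eq:levels} gives $\int_{\{n>1/2\}}f\geq\pi$. Hence
\begin{equation}\label{eq:mass}
\int_\Omega(n-n_0)\sqrt f\ \geq\ \frac14\int_{\{n>1/2\}}\sqrt f\ \geq\ \frac{\pi}{4\sqrt{\max f}}.
\end{equation}
The function $1-n_0/n$ takes values in $[0,1]$, vanishes on $\partial\Omega$, and has gradient $-n_0A\nabla u/n^3$. Moreover $\Delta u=\tr A-2\kappa\geq2n\sqrt f-2\kappa$. Using $|\nabla u|^2\leq2$ and integrating by parts, we find
\[
2n_0\int_\Omega\frac q{n^3}\ \geq\ n_0\int_\Omega\frac{A(\nabla u,\nabla u)}{n^3}
=\int_\Omega\Big(1-\frac{n_0}n\Big)\Delta u\ \geq\ 2\int_\Omega(n-n_0)\sqrt f-2\kappa\Area\Omega .
\]
Insert this and \eqref{eq:mass} in \eqref{eq:levels}, with $t=n_0$. We obtain
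\[
\int_\Omega f\ \geq\ 2\pi(1-n_0)+\kappa\Big(\frac{\pi}{4\sqrt{\max f}}-\kappa\Area\Omega\Big),
\]
that is, $2\pi n_0\geq\eta$.
\end{proof}

\section{Bounds on the second derivatives}\label{sc:second}

The goal of this section is the following estimate. The letters $c$ and $C$ denote positive constants which depend only on the data. They can be chosen uniformly along any smooth path of admissible data parameterized by $[0,1]$.

\begin{proposition}\label{pr:second}
Every solution satisfies $cg\leq A\leq Cg$ on $\Omega$, and $u_\nu\geq c$ on $\partial\Omega$.
\end{proposition}

Write $\psi=\det A=fw$ and $T=\tr A$, and let $(A^{ij})$ be the inverse of $A$. By Lemma \ref{lm:first} and Proposition \ref{pr:slope}, both $w$ and $\psi$ lie between $c$ and $C$, and $|u|+|\nabla u|\leq C$. Since the dimension is two,
\begin{equation}\label{eq:dim2}
T\geq c,\qquad\tr A^{-1}=T/\psi,\qquad(\tr A^{-1})g-A^{-1}=A/\psi .
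\end{equation}
We use the elliptic operator
\[
Lv=A^{ij}v_{ij}+\frac2w\langle\nabla u,\nabla v\rangle .
\]
Differentiating $\log\det A=\log f+\log w$ gives
\begin{equation}\label{eq:diff}
A^{ij}A_{ij,l}=(\log f)_l-\frac2wh_l .
\end{equation}

\subsection{Two barriers}

\begin{lemma}\label{lm:E}
We have $|Lh|\leq CT$. There is $\lambda>0$, depending only on the data, such that $E=e^{\lambda h}$ satisfies $LE\geq cT$ on $\Omega$.
\end{lemma}

\begin{proof}
Equations \eqref{eq:dh}, \eqref{eq:ricci}, \eqref{eq:dim2} and \eqref{eq:diff} give
\[
Lh=T-2\kappa+\langle\nabla\log f,\nabla u\rangle+\frac K\psi A(\nabla u,\nabla u).
\]
This proves the first assertion. Since $A^{ij}h_ih_j=A(\nabla u,\nabla u)$,
\[
\frac{LE}{\lambda E}=T-2\kappa+\langle\nabla\log f,\nabla u\rangle+\Big(\lambda+\frac K\psi\Big)A(\nabla u,\nabla u).
\]
Choose $\lambda$ so that $\lambda\psi+K\geq(|\nabla\log f|+4\kappa)^2$. The eigenvalues of $A$ are at least $\psi/T$, so
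\[
\frac T4+\Big(\lambda+\frac K\psi\Big)A(\nabla u,\nabla u)\geq\frac T4+\frac{(\lambda\psi+K)|\nabla u|^2}{T}\geq\big(|\nabla\log f|+4\kappa\big)|\nabla u| .
\]
Therefore
\[
\frac{LE}{\lambda E}\geq\frac{3T}4-2\kappa+4\kappa|\nabla u|\geq\frac T2 .
\]
The last inequality is clear where $|\nabla u|\geq1/2$. Elsewhere it follows from Lemma \ref{lm:first}(2).
\end{proof}

Let $d$ be the distance to $\partial\Omega$. Fix a closed collar of $\partial\Omega$ on which $d$ is smooth and its level curves have geodesic curvature $k_d\geq k_0>0$. On this collar, extend $\nu$ and $\tau$ by $\nu=-\nabla d$ and $\tau=J\nu$.

\begin{lemma}\label{lm:barrier}
Let $v$ be a smooth function on the collar with $|v|\leq C_1$ and $Lv\leq C_1T$. If $v|_{\partial\Omega}$ attains its minimum at $x_0$, then $v_\nu(x_0)\leq C_2$, where $C_2$ depends only on $C_1$ and the data.
\end{lemma}

\begin{proof}
For a large constant $M$, consider $\rho=-d+Md^2$ on $U=\{d\leq1/(4M)\}$. There $|\nabla\rho|\leq1$ and
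\[
\nabla^2\rho=(1-2Md)k_d\,\tau\otimes\tau+2M\,\nu\otimes\nu .
\]
We have $A^{\tau\tau}A^{\nu\nu}\geq1/\psi$. So for $M\geq k_0/4$,
\[
L\rho\geq\frac{k_0}2A^{\tau\tau}+2MA^{\nu\nu}-C\geq\frac{k_0}4\tr A^{-1}+\sqrt{k_0M/\psi}-C,
\]
with $C$ independent of $M$. Fix $M$ so large that $U$ lies in the collar and $L\rho\geq cT$ on $U$.

The function $\rho$ vanishes on $\partial\Omega$ and is a negative constant on the inner boundary of $U$. Hence, for $C_2$ large enough, $v-v(x_0)-C_2\rho$ is a supersolution of $L$ on $U$ and is non-negative on $\partial U$. It is therefore non-negative on $U$. It vanishes at $x_0$, so $v_\nu(x_0)\leq C_2\rho_\nu(x_0)=C_2$.
\end{proof}

\subsection{Estimates on the boundary}

\begin{lemma}\label{lm:boundary}
On $\partial\Omega$ we have $c\leq h_\nu\leq C$, $u_\nu\geq c$ and $T\leq C$.
\end{lemma}

\begin{proof}
The function $h$ is constant on $\partial\Omega$, so Lemmas \ref{lm:E} and \ref{lm:barrier} give $h_\nu\leq C$ at every boundary point. For the lower bound, fix a smooth function $\zeta$ on $\Omega$ with $\zeta=0$ and $\zeta_\nu=1$ on $\partial\Omega$. By \eqref{eq:dim2}, $|L\zeta|\leq CT$. So $L(E-\varepsilon\zeta)\geq0$ for some $\varepsilon>0$ depending only on the data. Since $E-\varepsilon\zeta$ is constant on $\partial\Omega$, it attains its maximum at every boundary point. Thus $E_\nu\geq\varepsilon$, and $h_\nu\geq c$.

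Next consider $v=\langle\nabla u,\nu\rangle$ on the collar. We have
\[
v_{ij}=A_{li,j}\nu_l+u_{li}\nu_{l,j}+u_{lj}\nu_{l,i}+u_l\nu_{l,ij},\qquad A^{ij}u_{li}=\delta_{jl}-\kappa A^{jl}.
\]
Together with \eqref{eq:ricci}, \eqref{eq:dim2} and \eqref{eq:diff}, this shows that $|Lv|\leq CT$. Let $x_0$ be a minimum point of $v$ on $\partial\Omega$. Since $\nabla_\nu\nu=0$, Lemma \ref{lm:barrier} gives $A_{\nu\nu}(x_0)\leq C$. Also $0=v_\tau=A_{\tau\nu}+ku_\tau$ at $x_0$. So at this point
\[
c\leq h_\nu=A_{\nu\nu}u_\nu+A_{\tau\nu}u_\tau=A_{\nu\nu}u_\nu-ku_\tau^2\leq Cu_\nu .
\]
This bounds $u_\nu$ from below on all of $\partial\Omega$.

It follows that $(\tau,\nabla u)$ is a uniformly non-degenerate basis along $\partial\Omega$. There $A\nabla u=\nabla h=h_\nu\nu$, so that
\[
A(\tau,\nabla u)=0,\qquad A(\nabla u,\nabla u)=h_\nu u_\nu\leq C .
\]
The matrix of the form $A$ in this basis has determinant $\psi u_\nu^2$. Hence $A(\tau,\tau)=\psi u_\nu/h_\nu\leq C$, and $T\leq C$.
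\end{proof}

\subsection{The global estimate}

\begin{proof}[Proof of Proposition \ref{pr:second}]
Since $\det A\geq c$, it remains to bound $A$ from above. Consider the function $\log A(\xi,\xi)+BE$ on the unit tangent bundle, where $B>0$ is a constant. We show that, for $B$ large in terms of the data, its maximum is not attained over an interior point. Lemma \ref{lm:boundary} then completes the proof.

Suppose that the maximum is attained at a unit vector $e_1$ over $x_0\in\Int\Omega$. The frame $(e_1,Je_1)$ diagonalizes $A$ at $x_0$, and $T/2\leq A_{11}\leq T$ there. Extend $e_1$ by parallel transport along the geodesics issued from $x_0$, and put $b=A(e_1,e_1)$. Then $\log b+BE$ has a local maximum at $x_0$. At that point $b_i=A_{11,i}$ and $b_{ii}=A_{11,ii}$ for each $i$. All the formulas below are evaluated at $x_0$.

Differentiating \eqref{eq:diff} gives
\[
\sum_i\frac{A_{ii,11}}{A_{ii}}=\sum_{i,j}\frac{A_{ij,1}^2}{A_{ii}A_{jj}}+(\log f)_{11}-\frac2wh_{11}-\frac4{w^2}h_1^2 .
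\]
By \eqref{eq:dh} and \eqref{eq:ricci}, $h_1=O(T)$ and $h_{11}=A_{11,l}u_l+O(T^2)$. Commuting covariant derivatives, we also have $A_{11,ii}=A_{ii,11}+O(T)$ for each $i$. With \eqref{eq:dim2}, this yields
\[
Lb\geq\sum_{i,j}\frac{A_{ij,1}^2}{A_{ii}A_{jj}}-CT^2\geq\frac{A_{11,1}^2}{A_{11}^2}+\frac{2A_{12,1}^2}{\psi}-CT^2 .
\]
Consequently
\[
A_{11}\,L\log b=Lb-\frac{A_{11,1}^2}{A_{11}^2}-\frac{A_{11,2}^2}{\psi}\geq\frac{2A_{12,1}^2-A_{11,2}^2}{\psi}-CT^2 .
\]
By \eqref{eq:ricci}, $|A_{11,2}-A_{12,1}|\leq C$, so $A_{11,2}^2\leq2A_{12,1}^2+C$. We conclude that $L\log b\geq-CT$, with $C$ independent of $B$. By Lemma \ref{lm:E}, $L(\log b+BE)\geq(Bc-C)T$. For large $B$ this is positive, which is impossible at an interior maximum.
\end{proof}

\section{Existence of isometric immersions}\label{sc:exist}

In this section we solve the boundary value problem by deformation from a Euclidean disc, and deduce Theorems \ref{tm:exist} and \ref{tm:gauss}.

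\subsection{Deformation of the data}

Let $\Omega=\{|z|\leq R\}$ with $R\leq2$, and let $o=0$. The \emph{standard data} are
\[
g_0=|dz|^2,\qquad f_0=\frac1{16-|z|^2},\qquad\kappa_0=0 .
\]
We have $1/16\leq f_0\leq1/12$ and $\int_\Omega f_0\leq\pi/3$, so these data are admissible. The function $u_0=|z|^2/8$ is a solution for them. Let $\sigma_0$ be its boundary constant.

\begin{proposition}\label{pr:degree}
Let $(g_t,f_t,\kappa_t)_{t\in[0,1]}$ be a smooth path of admissible data on $\Omega$ which starts at the standard data. Then there is a solution for $(g_1,f_1,\kappa_1)$.
\end{proposition}

\begin{proof}
Let $\mathcal U$ be the set of triples $(t,u,\sigma)\in[0,1]\times C^{2,1/2}(\Omega)\times\R$ such that $u(o)=0$ and the open conditions \eqref{eq:open} hold for the data at time $t$. Define a smooth map $\Phi:\mathcal U\to C^{0,1/2}(\Omega)\times C^{1,1/2}(\partial\Omega)$ by
\[
\Phi(t,u,\sigma)=\big(\log\det A-\log(f_tw),\ h|_{\partial\Omega}-\sigma\big).
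\]
Its derivative with respect to $(u,\sigma)$ is
\[
(v,\dot\sigma)\mapsto\Big(Lv+\frac{2\kappa_t}{w}v,\ \big(\langle\nabla u,\nabla v\rangle+\kappa_tv\big)\big|_{\partial\Omega}-\dot\sigma\Big).
\]
The boundary operator is oblique, since $u_\nu>0$. The constraint $v(o)=0$ lowers the index by one, and the unknown $\dot\sigma$ raises it by one. So by (F1) this derivative is Fredholm of index $0$, and $\Phi$ is Fredholm of index $1$.

The set $Z=\Phi^{-1}(0)$ is compact. Indeed, its elements are solutions by (F1). By Lemma \ref{lm:first} and Propositions \ref{pr:slope} and \ref{pr:second}, they are bounded in $C^2$, and the inequalities \eqref{eq:open} hold with uniform positive lower bounds. Since $\log\det$ is concave, (F2) gives a bound in $C^3$. So every sequence in $Z$ has a subsequence converging in $\mathcal U$.

Next, $(u_0,\sigma_0)$ is the only zero at $t=0$. Let $(u,\sigma)$ be a zero. The conditions \eqref{eq:open} hold along the segment from $u_0$ to $u$, and $\kappa_0=0$. So $v=u-u_0$ solves a homogeneous, linear, uniformly elliptic equation without term of order zero, and
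\[
\tfrac12\langle\nabla u+\nabla u_0,\nabla v\rangle=\sigma-\sigma_0\quad\text{on }\partial\Omega .
\]
If $v$ were not constant, Hopf's lemma would give $\sigma>\sigma_0$ at its maximum and $\sigma<\sigma_0$ at its minimum. Hence $v=v(o)=0$ and $\sigma=\sigma_0$. The same argument shows that the derivative with respect to $(u,\sigma)$ at this zero is injective. It is therefore invertible.

Suppose now that there is no zero at $t=1$. By (F3) and the compactness of $Z$, there is an open neighborhood $\mathcal V$ of $Z$, with $\overline{\mathcal V}\subset\mathcal U$, such that $\Phi$ is proper on $\overline{\mathcal V}$. For all $y$ close enough to $0$, the compact set $Z_y=\Phi^{-1}(y)\cap\overline{\mathcal V}$ is contained in $\mathcal V$ and does not meet $\{t=1\}$. By properness and the inverse function theorem, it meets $\{t=0\}$ in exactly one point, and does so transversally. By (F3) we may take $y$ to be a regular value. Then $Z_y$ is a compact one-dimensional manifold with exactly one boundary point, which is impossible.
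\end{proof}

\subsection{Extension of a positive disc}

\begin{proof}[Proof of Theorem \ref{tm:exist}]
By uniformization, we may assume that $D=\{|z|\leq1\}$ and $g=e^{2\varphi}|dz|^2$, with $\varphi$ smooth up to the boundary. In this proof $\Delta$ and $\nabla$ are Euclidean, and $dx\,dy$ is the Lebesgue measure. The curvature measure of $g$ is $\mu\,dx\,dy$, where $\mu=-\Delta\varphi>0$. Extend $\varphi$ smoothly to $\{|z|\leq1+\delta_0\}$, for some $\delta_0\in(0,1]$, keeping $\mu>0$. Let $\Lambda$ be the maximum of $|\nabla\varphi|$ on this larger disc.

For $\delta\in(0,\delta_0]$, let $\Omega=\{|z|\leq1+\delta\}$. Choose a smooth convex function $\chi$ on $[0,1+\delta]$ which vanishes on $[0,1]$ and has $\chi'(1+\delta)=\Lambda$. Put $\tilde\varphi=\varphi+\chi(|z|)$. Then $0\leq\chi\leq\Lambda$, the function $\chi(|z|)$ is subharmonic, and $\partial_r\tilde\varphi\geq0$ on $\partial\Omega$. For $t\in[0,1]$ define
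\[
g_t=e^{2t\tilde\varphi}|dz|^2,\qquad f_t=e^{-2t\tilde\varphi}\big(t\mu+(1-t)f_0\big).
\]
The boundary curvature and the Gauss curvature of $g_t$ satisfy
\[
k_t=e^{-t\tilde\varphi}\Big(\frac1{1+\delta}+t\,\partial_r\tilde\varphi\Big)>0,\qquad
K_t=-te^{-2t\tilde\varphi}\Delta\tilde\varphi\leq f_t .
\]
So condition (a) of Definition \ref{df:data} holds.

The functions $|\tilde\varphi|$, $\mu$ and $1/\mu$ are bounded independently of $\delta$. Hence there is a constant $C_0$, \emph{independent of $t$ and $\delta$}, which bounds the diameter and the area of $(\Omega,g_t)$, as well as $\max f_t$ and $1/\min f_t$. First fix $\kappa>0$ so small that
\[
8\kappa C_0\leq1,\qquad64\kappa^2C_0\leq1,\qquad\varepsilon_0:=\kappa\Big(\frac\pi{4\sqrt{C_0}}-\kappa C_0\Big)>0 .
\]
Since $\int_DK\leq2\pi$, we can then fix $\delta$ so small that
\[
I:=\int_\Omega\mu\,dx\,dy<2\pi+\varepsilon_0 .
\]
Put $\kappa_t=t\kappa$. Condition (b) holds by the choice of $\kappa$. The number in condition (c) satisfies
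\[
\eta_t\geq2\pi+t\varepsilon_0-tI-(1-t)\frac\pi3=t(2\pi+\varepsilon_0-I)+(1-t)\frac{5\pi}3>0 .
\]

We have obtained a smooth path of admissible data which starts at the standard data. Proposition \ref{pr:degree} gives a solution $u$ at $t=1$. On $D$ we have $g_1=g$ and $f_1=K$. So Lemma \ref{lm:darboux}, applied to $u|_D$, gives an isometric immersion of $D$ which is smooth up to the boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:gauss}]
Repeat the construction with $\kappa=0$, and with $\delta$ so small that $I<\Theta$. The data are admissible for all $t$, because $\Theta<2\pi$. By Lemma \ref{lm:darboux} and Proposition \ref{pr:slope}, the resulting immersion satisfies
\[
\langle N,\mathbf e\rangle=n\geq1-\frac I{2\pi}>1-\frac\Theta{2\pi}.
\]
The unit vectors satisfying $\langle N,\mathbf e\rangle>1-\Theta/2\pi$ form a spherical cap of area $\Theta$.
\end{proof}

\end{document}
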